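\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\langle}
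\newcommand{\ra}{\rangle}

\title[The generalized K\"ahler Calabi conjecture]{Holomorphic Courant algebroids and \\ the generalized K\"ahler Calabi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Apostolov, Fu, Streets and Ustinovskiy conjectured that a compact generalized K\"ahler manifold defined by two closed pure spinors has a unique solution of Gualtieri's generalized Calabi-Yau equation in its class, and that the generalized K\"ahler-Ricci flow converges to it. We prove these conjectures in all dimensions, for spinors of any type and with no assumption on the three-form flux. The new step is to show that the holomorphic Courant algebroid of such a manifold is split, by means of a duality for holomorphic sections of its spinor bundle. The underlying complex manifolds are therefore Hermitian-symplectic, which brings the problem within reach of recent theorems of Chen-Zheng and Streets.
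\end{abstract}

\maketitle

\section{Introduction}

By Yau's proof of the Calabi Conjecture \cite{Yau}, each K\"ahler class on a compact complex manifold with a holomorphic volume form $\Omega$ contains exactly one Ricci-flat metric $\omega$. In Hitchin's generalized geometry \cite{Hitchin}, the forms $\Omega$ and $e^{i\omega}$ are objects of the same kind, namely closed pure spinors, and the Monge-Amp\`ere equation says that their lengths have constant ratio. Gualtieri \cite{Gthesis} observed that this condition makes sense for any generalized K\"ahler structure defined by closed pure spinors $\psi_1,\psi_2$. It is known as the generalized Calabi-Yau equation.

The corresponding extension of the Calabi Conjecture was formulated by Apostolov, Fu, Streets and Ustinovskiy \cite{AFSU}, after work of Apostolov and Streets on the nondegenerate case \cite{AS}. It predicts that every generalized K\"ahler class with closed pure spinors contains a unique solution. Uniqueness is proved in \cite{AFSU}, together with the fact that a solution is K\"ahler and Ricci-flat in the classical sense.

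Existence is a problem of a different nature. The complex manifolds underlying a generalized K\"ahler structure need not be K\"ahler, and the closed three-form $H_0$ which twists the geometry need not be exact. The conjecture thus contains the assertion that the two spinors force both properties. The long-time existence theorem for the generalized K\"ahler-Ricci flow in \cite{AFSU} takes the K\"ahler property as a hypothesis, and its removal is left open there (see \cite[Remark 1.3]{AFSU}).

The purpose of this paper is to prove the conjecture. In the language of Garcia-Fernandez, Rubio, Shahbazi and Tipler \cite{GRST}, a pluriclosed metric is regarded as a metric on a fixed holomorphic Courant algebroid $Q$, and the canonical metric appears in its Aeppli class as a critical point of the dilaton functional. A generalized K\"ahler class determines both $Q$ and the Aeppli class, and we will see that the generalized Calabi-Yau equation is the critical point equation. By \cite{GRST}, a critical point can exist only if $Q$ is split. This is a holomorphic obstruction to the conjecture, and our main task is to show that it always vanishes.

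Once $Q$ is split, we conclude with two recent results, both available as preprints, which we use without reproving them. Chen and Zheng \cite{CZ} have shown that compact Hermitian-symplectic manifolds are K\"ahler, and Streets \cite{Streets} has shown that the pluriclosed flow converges on K\"ahler manifolds with $c_1=0$. For structures of symplectic type the Hermitian-symplectic property is classical (see \cite{EFG}), and these two theorems apply directly. In general no taming form is given, and our contribution is to produce one.

\subsection{Summary of results}

Let $M$ be a compact connected manifold of dimension $2n$ with a closed three-form $H_0$. A generalized K\"ahler structure $m=(g,b,I,J)$ consists of a metric, a two-form and two orthogonal complex structures, such that
$$
-d^c_I\omega_I=H_0+db=d^c_J\omega_J .
$$
We write $X=(M,I)$, $X'=(M,J)$ and $\omega=\omega_I$. The form $2i\partial\omega$ is closed and defines an exact holomorphic Courant algebroid $Q$ over $X$. When $m$ is given by two closed pure spinors, it is said to have \emph{holomorphically trivial canonical bundles} (see Definition \ref{def:trivial}). Our first result does not depend on \cite{CZ,Streets}.

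\begin{introthm}{\ref{th:split}}
Let $m$ be a generalized K\"ahler structure on $M$. Assume that either
\begin{enumerate}[i)]
\item $m$ has holomorphically trivial canonical bundles, or
\item $K_X$ is holomorphically trivial and $H^1(X',\cO_{X'})=0$.
\end{enumerate}
Then $Q\cong TX\oplus T^*X$. Consequently, $H_0$ is exact and $\omega$ is the $(1,1)$-part of a symplectic form.
\end{introthm}

The proof takes place in the holomorphic spinor bundle $S$ of $Q$, whose sections are sums of $(p,0)$-forms. The two pure spinors yield a holomorphic volume form $\Omega$ on $X$, which is itself a section of $S$. A splitting of $Q$ arises from a holomorphic section of $S$ that pairs non-trivially with $\Omega$. Such a section need not exist on a general pluriclosed manifold (see Example \ref{ex:Kodaira}). In our setting, however, Gualtieri's Hodge theory \cite{GHodge} computes $H^0(X,S)$ a second time, as a Dolbeault cohomology of the \emph{other} complex manifold $X'$. Duality on that side shows that the pairing on $H^0(X,S)$ is non-degenerate (see Proposition \ref{prop:duality}).

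In Section \ref{sec:canonical} we turn to the equation. Proposition \ref{prop:dilaton} expresses the dilaton functional of $\omega$ as the integral of $|\psi_1||\psi_2|$, so that it has a cohomological upper bound, attained exactly by the solutions. We then prove Conjectures 1.1 and 1.2 of \cite{AFSU}.

\begin{introthm}{\ref{th:main}}
Let $m$ be a generalized K\"ahler structure on $M$ with holomorphically trivial canonical bundles. Then the class $[m]$ contains a unique generalized Calabi-Yau geometry $m_\infty=(g_\infty,b_\infty,I,J_\infty)$, and $g_\infty$ is K\"ahler and Ricci-flat for both $I$ and $J_\infty$. The generalized K\"ahler-Ricci flow starting at $m$ exists for all time, stays in $[m]$, and converges smoothly and exponentially to $m_\infty$.
\end{introthm}

This classifies the structures in question. Up to deformation within the class and a finite cover, they are products of flat tori, Calabi-Yau manifolds with $J=\pm I$, and hyperk\"ahler manifolds with two complex structures from the twistor sphere (see Corollary \ref{cor:structure}). It also proves the contractibility conjecture of \cite{AFSU} for all structures with holomorphically trivial canonical bundles (see Corollary \ref{cor:contractible}).

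\section{The generalized Calabi-Yau equation}

\subsection{Definition and basic properties}

Throughout, $M$ is a compact connected manifold of dimension $2n$ and $H_0$ is a closed real three-form. For a hermitian structure $(g,I)$ we set $\omega_I=g(I\cdot,\cdot)$ and $d^c_I=i(\dbar-\partial)$.

\begin{definition}
A \emph{generalized K\"ahler structure} is a tuple $m=(g,b,I,J)$, where $g$ is a riemannian metric, $b$ is a real two-form and $I,J$ are integrable $g$-orthogonal complex structures, such that
\begin{equation}\label{eq:GK}
-d^c_I\omega_I=H=d^c_J\omega_J, \qquad H:=H_0+db.
\end{equation}
\end{definition}

We keep the notation $X=(M,I)$, $X'=(M,J)$ and $\omega=\omega_I$. Bidegrees of forms and the operators $\partial,\dbar$ refer to $X$ unless otherwise stated.

The bundle $(TM\oplus T^*M)\otimes\CC$ acts on complex forms by the Clifford product $(V+\xi)\cdot\alpha=i_V\alpha+\xi\wedge\alpha$. It is the direct sum of the isotropic subbundles
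$$
\ell_I=\{V-gV \mid V\in T^{0,1}X\},\qquad \ell_J=\{V+gV\mid V\in T^{0,1}X'\}
$$
and their conjugates. By \cite{Gthesis,GKahler}, equation \eqref{eq:GK} says that
$$
L_1=\ell_I\oplus\ell_J,\qquad L_2=\ell_I\oplus\bar\ell_J
$$
define generalized complex structures which are integrable with respect to $d_H=d+H\wedge$. The forms annihilated by $L_j$ make up a line bundle $K_j$, the \emph{canonical bundle} of $L_j$.

For a $k$-form $\alpha$ let $\alpha^\top=(-1)^{k(k-1)/2}\alpha$, and extend this map linearly. The \emph{Mukai pairing} $(\alpha,\gamma)$ is the component of degree $2n$ of $\alpha^\top\wedge\gamma$. It satisfies
\begin{equation}\label{eq:Mukai}
(e^B\wedge\alpha,e^B\wedge\gamma)=(\alpha,\gamma),\qquad (v\cdot\alpha,\gamma)=(\alpha,v\cdot\gamma)
\end{equation}
for any complex two-form $B$ and any $v=V+\xi$. Moreover, for any complex three-form $\eta$ and $d_\eta=d+\eta\wedge$, we have
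\begin{equation}\label{eq:Stokes}
d(\alpha^\top\wedge\gamma)=\pm\big((d_\eta\alpha)^\top\wedge\gamma+\alpha^\top\wedge d_\eta\gamma\big),
\end{equation}
with the plus sign for even $\alpha$ and the minus sign for odd $\alpha$. In particular, $\int_M(\alpha,d_H\gamma)=0$ whenever $d_H\alpha=0$.

\begin{definition}[\cite{AFSU,Gthesis}]\label{def:trivial}
The structure $m$ has \emph{holomorphically trivial canonical bundles} if, for $j=1,2$, there is a nowhere vanishing section $\psi_j$ of $K_j$ with $d_H\psi_j=0$. It is a \emph{generalized Calabi-Yau geometry} if, in addition, the function
\begin{equation}\label{eq:Phi}
\Phi=\log\left|\frac{(\psi_2,\bar\psi_2)}{(\psi_1,\bar\psi_1)}\right|
\end{equation}
is constant.
\end{definition}

\begin{remark}\label{rem:symmetry}
In \cite{AFSU} the spinors are closed for $d_{H_0}$. They correspond to ours by $\psi\mapsto e^b\wedge\psi$, which preserves \eqref{eq:Phi}. Other sign conventions interchange or conjugate $\psi_1$ and $\psi_2$, and do not affect Definition \ref{def:trivial}. The definition is also symmetric in $I$ and $J$, since $\psi_1^\top$ and $\bar\psi_2^\top$ are closed spinors for the structure $(g,-b,J,I)$ with flux $-H_0$.
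\end{remark}

\subsection{Generalized K\"ahler classes and the existence question}

The analogue of a K\"ahler class is defined through deformations which fix $I$ and the Poisson tensor $\sigma=\frac12[I,J]g^{-1}$. Following \cite{AFSU,GS}, a \emph{canonical deformation} is a smooth path $m_t=(g_t,b_t,I,J_t)$ of generalized K\"ahler structures such that
\begin{equation}\label{eq:canonical}
\frac{d}{dt}(g_t,b_t,J_t)=\cA(\kappa_t),
\end{equation}
where $\kappa_t$ is a closed real two-form of type $(1,1)$ for $J_t$. Here $\cA$ is an explicit linear bundle map built from $I$ and $\sigma$ alone, and hence independent of $t$. Beyond this, we only need to know that $\dot\omega_t=\kappa_t^{1,1}$.

The deformation is \emph{exact} if $\kappa_t=d(J_tdf_t)$ for a smooth family of functions $f_t$. The \emph{generalized K\"ahler class} $[m]$ is the set of structures joined to $m$ by exact canonical deformations.

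Let $\rho_B(\omega)$ denote the Ricci form of the Bismut connection of $\omega$. The \emph{pluriclosed flow} \cite{ST1} is the equation $\dot\omega_t=-\rho_B(\omega_t)^{1,1}$. We collect the known results that we need.

\begin{theorem}[\cite{AFSU,GS,ST2}]\label{th:known}
Let $m$ have holomorphically trivial canonical bundles.
\begin{enumerate}[i)]
\item One has $\rho_B(\omega)=c\,d(Jd\Phi)$, where $c=\pm\frac12$ depends only on conventions.
\item The solution $\omega_t$ of the pluriclosed flow starting at $\omega$ is part of a canonical deformation $m_t$ of $m$ with $\kappa_t=-\rho_B(\omega_t)$. Each $m_t$ lies in $[m]$ and has holomorphically trivial canonical bundles.
\item If $m$ is a generalized Calabi-Yau geometry, then $g$ is K\"ahler and Ricci-flat for both $I$ and $J$, and $m$ is the only generalized Calabi-Yau geometry in $[m]$.
\end{enumerate}
\end{theorem}

These statements are summarized in \cite[Sec. 1.3--1.5]{AFSU}. Up to a constant rescaling of time, the path in ii) is the \emph{generalized K\"ahler-Ricci flow}, in the gauge where $I$ is fixed.

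\begin{conjecture}[{\cite[Conj. 1.1 and 1.2]{AFSU}}]\label{conj}
If $m$ has holomorphically trivial canonical bundles, then $[m]$ contains a unique generalized Calabi-Yau geometry, and the generalized K\"ahler-Ricci flow starting at $m$ exists for all time and converges to it.
\end{conjecture}

By Theorem \ref{th:known} iii), the conjecture can only hold if $X$ is K\"ahler and $H_0$ is exact.

\section{Bott-Chern algebroids: spinors and splittings}

\subsection{The spinor bundle}

In this section we attach a holomorphic vector bundle to $m$, whose global sections will control the isomorphism class of $Q$. By \eqref{eq:GK}, the form $2i\partial\omega$ is closed. It defines an exact holomorphic Courant algebroid $Q$, with underlying bundle $T^{1,0}X\oplus\Lambda^{1,0}$ and Dolbeault operator
$$
\dbar_Q(V+\xi)=\dbar V+\dbar\xi+i_V(2i\partial\omega).
$$
In the language of \cite{GRST}, $Q$ is an exact Bott-Chern algebroid and $\omega$ is a hermitian metric on it. The isomorphism class of $Q$ is the class of $2i\partial\omega$ modulo $d\Omega^{2,0}$ \cite{GKahler}. Thus $Q$ is \emph{split}, that is, isomorphic to $TX\oplus T^*X$, if and only if
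\begin{equation}\label{eq:split}
2i\partial\omega=d\beta\qquad\text{for some }\beta\in\Omega^{2,0}.
\end{equation}

Along an exact canonical deformation we have $\dot\omega=\partial a^{0,1}+\dbar a^{1,0}$ for a real one-form $a$, and hence $\partial\dot\omega=-d(\partial a^{1,0})$. Both the isomorphism class of $Q$ and the Aeppli class of $\omega$ are therefore invariants of $[m]$.

\begin{lemma}\label{lem:HS}
If $Q$ is split, then $H_0$ is exact and $\omega$ is the $(1,1)$-part of a symplectic form.
\end{lemma}

\begin{proof}
From \eqref{eq:split} and its conjugate we get $d\operatorname{Re}\beta=i\partial\omega-i\dbar\omega=H$ and $d\operatorname{Im}\beta=d\omega$. The closed form $\omega-\operatorname{Im}\beta$ has positive $(1,1)$-part $\omega$, so it is non-degenerate.
\end{proof}

\begin{definition}
The \emph{spinor bundle} of $Q$ is the holomorphic vector bundle $S=\bigoplus_p\Lambda^{p,0}$ with Dolbeault operator
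$$
\dbar_S s=\dbar s+2i\partial\omega\wedge s .
$$
For $s,s'\in S$, we denote by $\la s,s'\ra\in K_X$ the $(n,0)$-component of $s^\top\wedge s'$.
\end{definition}

We have $\dbar_S^2=0$ because $\dbar\partial\omega=0$, and $Q$ acts holomorphically on $S$ by the Clifford product. The $(n,1)$-component of \eqref{eq:Stokes}, with $\eta=2i\partial\omega$, shows that $\la\cdot,\cdot\ra\colon S\otimes S\to K_X$ is holomorphic. We write $s_p$ for the component of $s$ in $\Lambda^{p,0}$.

The next lemma places $S$ inside the bundle of all forms. The relation between $d_H$ and $\dbar_S$ in part i) is known from the work of Gualtieri \cite{GKahler} and Cavalcanti \cite{Cavalcanti}.

\begin{lemma}\label{lem:W}
Let $W$ be the bundle of forms annihilated by $\ell_I$.
\begin{enumerate}[i)]
\item The map $s\mapsto e^{i\omega}\wedge s$ is an isomorphism from $S$ onto $W$, and
\begin{equation}\label{eq:dH}
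d_H(e^{i\omega}\wedge s)=e^{i\omega}\wedge(\partial s+\dbar_Ss).
\end{equation}
\item The formula $(\alpha,\bar\alpha)=(-i)^n|\alpha|^2\,\omega^n/n!$ defines a positive definite hermitian norm on $W$.
\item For each non-zero $\tau\in\Lambda^n\bar\ell_I$ there is a non-zero $\nu\in\Lambda^{0,n}$ such that, for all $s,s'\in S$,
\begin{equation}\label{eq:tau}
\big(e^{i\omega}\wedge s,\ \tau\cdot(e^{i\omega}\wedge s')\big)=\la s,\varepsilon s'\ra\wedge\nu,
\end{equation}
where $\varepsilon$ acts on $\Lambda^{p,0}$ by $(-1)^{np}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $i_V\omega=g(IV,\cdot)$, we have
\begin{equation}\label{eq:action}
(V-gV)\cdot(e^{i\omega}\wedge\gamma)=
\begin{cases}
e^{i\omega}\wedge i_V\gamma, & V\in T^{0,1}X,\\
e^{i\omega}\wedge(i_V\gamma-2\,gV\wedge\gamma), & V\in T^{1,0}X,
\end{cases}
\end{equation}
for any form $\gamma$. The first line gives $W=e^{i\omega}\wedge S$. Equation \eqref{eq:dH} follows from $H+id\omega=2i\partial\omega$, which is the first equality in \eqref{eq:GK}.

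For ii), recall that
$$
s_p^\top\wedge\bar s_p\wedge\frac{\omega^{n-p}}{(n-p)!}=(-i)^p\|s_p\|_\omega^2\frac{\omega^n}{n!}.
$$
Products $s_p\wedge\bar s_{p'}$ with $p\neq p'$ do not contribute to the pairing, by type. Hence, for $\alpha=e^{i\omega}\wedge s$, equation \eqref{eq:Mukai} gives
$$
(\alpha,\bar\alpha)=(s,e^{-2i\omega}\wedge\bar s)=(-i)^n\sum_p2^{n-p}\|s_p\|^2_\omega\,\frac{\omega^n}{n!}.
$$

For iii), choose a basis $V_1,\dots,V_n$ of $T^{1,0}X$ with $g(V_j,\bar V_k)=\delta_{jk}$. Put $e_j=(V_j-gV_j)/\sqrt2$ and write $\tau=h\,e_1\cdots e_n$ with $h\in\CC^*$. The forms $gV_j$ are a unitary basis of $\Lambda^{0,1}$. By the second line of \eqref{eq:action},
\begin{equation}\label{eq:nu}
\tau\cdot(e^{i\omega}\wedge s')=e^{i\omega}\wedge(\nu\wedge s'+r),\qquad \nu=(-\sqrt2)^n\,h\;gV_1\wedge\dots\wedge gV_n,
\end{equation}
where $r$ has antiholomorphic degree less than $n$. Then $(s,r)=0$ and $\nu\wedge s'=\varepsilon s'\wedge\nu$, so \eqref{eq:tau} follows from \eqref{eq:Mukai}.
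\end{proof}

\subsection{Hodge theory and closed spinors}

So far only the pluriclosed structure $(g,I)$ has been used. The second complex structure enters through the bundles
$$
U^{p,q}=\Lambda^p\bar\ell_I\cdot\Lambda^q\bar\ell_J\cdot K_1,\qquad 0\leqslant p,q\leqslant n.
$$
With this indexing,
$$
K_1=U^{0,0},\quad K_2=U^{0,n},\quad \bar K_2=U^{n,0},\quad W=\bigoplus_qU^{0,q},\quad \overline W=\bigoplus_qU^{n,q}.
$$
We identify $\bar L_1$ with $L_1^*$, and denote by $d_L$ the Lie algebroid differential on sections of $\Lambda^\bullet\bar L_1$. Adjoints are taken with respect to the $L^2$ product defined by $g$.

\begin{theorem}[Gualtieri \cite{GHodge,GAnnals}, see also \cite{Cavalcanti}]\label{th:Hodge}
On a compact generalized K\"ahler manifold the following hold.
\begin{enumerate}[i)]
\item The bundle of complex forms is the orthogonal sum of the $U^{p,q}$. The conjugate of $U^{p,q}$ is $U^{n-p,n-q}$, and this is the only summand that has non-zero Mukai pairing with $U^{p,q}$.
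\item One has $d_H=\delta_I+\delta_J+\bar\delta_I+\bar\delta_J$, where the summands have bidegrees $(-1,0)$, $(0,-1)$, $(1,0)$ and $(0,1)$. For a section $a$ of $\Lambda^k\bar L_1$, the operator $\bar\delta=\bar\delta_I+\bar\delta_J$ satisfies
\begin{equation}\label{eq:Leibniz}
\bar\delta(a\cdot\alpha)=(d_La)\cdot\alpha+(-1)^ka\cdot\bar\delta\alpha .
\end{equation}
\item The laplacians satisfy $\Delta_{d_H}=4\Delta_{\bar\delta_I}=4\Delta_{\bar\delta_J}$.
\end{enumerate}
\end{theorem}

We call a form \emph{harmonic} if it lies in the kernel of these elliptic operators. They preserve each $U^{p,q}$, and a harmonic form is annihilated by $d_H$, $\bar\delta_I$ and $\bar\delta_J$. Let $S^q\subset S$ be the subbundle corresponding to $U^{0,q}\subset W$. In general, this grading of $S$ differs from the grading by degree of forms.

\begin{lemma}\label{lem:harmonic}
The decomposition $S=\bigoplus_qS^q$ is holomorphic. For a global smooth section $s$ of $S$ and $\alpha=e^{i\omega}\wedge s$, the following are equivalent: $s$ is holomorphic; $\alpha$ is harmonic; $d_H\alpha=0$.
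\end{lemma}

\begin{proof}
For a local section $\alpha$ of $W$, the component of $d_H\alpha$ orthogonal to $W$ is $\bar\delta_I\alpha$. By \eqref{eq:dH}, $d_H\alpha$ lies in $W$ exactly when $\dbar_Ss=0$. Hence $s$ is holomorphic if and only if $\bar\delta_I\alpha=0$. As $\bar\delta_I$ preserves $q$, the projections onto the $S^q$ are holomorphic.

If $s$ is global and holomorphic, then $\bar\delta_I\alpha=0$. Also $\bar\delta_I^*\alpha=0$, because $\bar\delta_I^*$ lowers $p$. Thus $\alpha$ is harmonic. A harmonic form is $d_H$-closed, and $d_H\alpha=0$ implies $\dbar_Ss=0$ by \eqref{eq:dH}.
\end{proof}

Consider now the line bundle
$$
\cL=\Lambda^n\bar\ell_I,
$$
which is smoothly isomorphic to $K_X^{-1}$. If $\tau$ is a section of $\cL$, then \eqref{eq:Leibniz}, applied to a local section of $K_1$, shows that $d_L\tau$ lies in $\bar\ell_J\otimes\cL$. The anchor identifies the Lie algebroid $\ell_J$ with $T^{0,1}X'$, and hence $\bar\ell_J\cong\ell_J^*$ with the $(0,1)$-forms of $X'$. Since $d_L$ is a derivation of square zero, it makes $\cL$ into a holomorphic line bundle \emph{over $X'$}.

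\begin{proposition}\label{prop:trivial}
The pairing $\la\cdot,\cdot\ra$ induces a holomorphic isomorphism $S^n\otimes S^0\cong K_X$. The structure $m$ has holomorphically trivial canonical bundles if and only if $S^0$ and $S^n$ are holomorphically trivial. In that case $K_X$ and $\cL$ are holomorphically trivial, over $X$ and $X'$ respectively.
\end{proposition}

\begin{proof}
A non-zero $\tau\in\cL$ maps $K_1$ onto $\bar K_2$, which pairs non-trivially with $K_2$ by Lemma \ref{lem:W} ii). By \eqref{eq:tau}, the holomorphic map $S^n\otimes S^0\to K_X$ is nowhere zero. Here we use that $\varepsilon$ acts on $S^0$ by a sign, since pure spinors are even or odd. The second claim follows from Lemma \ref{lem:harmonic}.

Given nowhere vanishing closed spinors $\psi_1,\psi_2$, define a nowhere vanishing section $\tau$ of $\cL$ by
\begin{equation}\label{eq:deftau}
\tau\cdot\psi_1=\bar\psi_2 .
\end{equation}
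Both $\psi_1$ and $\bar\psi_2$ are $d_H$-closed and of pure bidegree, so they are $\bar\delta$-closed. Then \eqref{eq:Leibniz} gives $(d_L\tau)\cdot\psi_1=0$. The map $a\mapsto a\cdot\psi_1$ is injective on $\Lambda^\bullet\bar L_1$, and so $d_L\tau=0$.
\end{proof}

\subsection{Duality and the splitting theorem}

On a compact K\"ahler manifold with trivial canonical bundle, Hodge symmetry and Serre duality imply that the wedge product of holomorphic forms of complementary degrees is a perfect pairing. This observation goes back to Bogomolov \cite{Bogomolov} and does not require a Ricci-flat metric. The key result of this paper is its analogue for $S$.

\begin{proposition}\label{prop:duality}
Assume that $\cL$ is holomorphically trivial over $X'$. Then, for any non-zero $s\in H^0(X,S)$, there exists $s'\in H^0(X,S)$ such that $\la s,s'\ra$ is not identically zero.
\end{proposition}

\begin{proof}
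Let $\tau$ be a nowhere vanishing section of $\cL$ with $d_L\tau=0$. The Clifford product with $\tau$ maps $U^{0,q}$ isomorphically onto $U^{n,q}$, and it annihilates $U^{1,q}$. Since $\bar\delta_I$ vanishes on sections of $\overline W$, equation \eqref{eq:Leibniz} gives
\begin{equation}\label{eq:chain}
\bar\delta_J(\tau\cdot\gamma)=(-1)^n\tau\cdot\bar\delta_J\gamma
\end{equation}
for every section $\gamma$ of $W$.

Let $\alpha=e^{i\omega}\wedge s$, which is harmonic by Lemma \ref{lem:harmonic}. The operator $\Delta_{d_H}$ is real, so $\bar\alpha$ is a harmonic section of $\overline W$, and in particular $\bar\delta_J\bar\alpha=0$. Write $\bar\alpha=\tau\cdot\chi$ for a section $\chi$ of $W$. Then $\bar\delta_J\chi=0$ by \eqref{eq:chain}. The Hodge decomposition for $\bar\delta_J$ preserves $W$, and hence
$$
\chi=\alpha'+\bar\delta_J\gamma',
$$
where $\alpha',\gamma'$ are sections of $W$ and $\alpha'$ is harmonic. Using \eqref{eq:chain} again,
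\begin{equation}\label{eq:decomp}
\bar\alpha=\tau\cdot\alpha'+\bar\delta_J\gamma,\qquad \gamma=(-1)^n\tau\cdot\gamma'.
\end{equation}

Let $\alpha^q$ and $\gamma^q$ be the components of $\alpha$ and $\gamma$ in $U^{0,q}$ and $U^{n,q}$. Each $\alpha^q$ is harmonic, and hence $d_H$-closed. By Theorem \ref{th:Hodge} i) and ii), followed by \eqref{eq:Stokes},
$$
\int_M(\alpha,\bar\delta_J\gamma)=\sum_{q=0}^{n-1}\int_M(\alpha^q,\bar\delta_J\gamma^{n-q-1})=\sum_{q=0}^{n-1}\int_M(\alpha^q,d_H\gamma^{n-q-1})=0 .
$$
Pairing \eqref{eq:decomp} with $\alpha$, we obtain from Lemma \ref{lem:W} ii) that
$$
\int_M(\alpha,\tau\cdot\alpha')=\int_M(\alpha,\bar\alpha)\neq0 .
$$
By Lemma \ref{lem:harmonic}, $\alpha'=e^{i\omega}\wedge s''$ for a holomorphic section $s''$. The even and odd parts of $s''$ are holomorphic, and hence so is $s'=\varepsilon s''$. By \eqref{eq:tau}, $\la s,s'\ra$ does not vanish identically.
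\end{proof}

We apply the duality to a section which is neither of the two given spinors, namely to the holomorphic volume form of $X$.

\begin{theorem}\label{th:split}
Let $m$ be a generalized K\"ahler structure on $M$. Assume that either
\begin{enumerate}[i)]
\item $m$ has holomorphically trivial canonical bundles, or
\item $K_X$ is holomorphically trivial and $H^1(X',\cO_{X'})=0$.
\end{enumerate}
Then $Q\cong TX\oplus T^*X$. Consequently, $H_0$ is exact and $\omega$ is the $(1,1)$-part of a symplectic form.
\end{theorem}

\begin{proof}
In both cases $K_X$ and $\cL$ are holomorphically trivial. In case i) this is Proposition \ref{prop:trivial}. In case ii) the bundle $\cL$ is smoothly trivial, and hence holomorphically trivial by the exponential sequence of $X'$.

Let $\Omega$ be a holomorphic volume form on $X$. Since $\partial\omega\wedge\Omega=0$ by type, $\Omega$ is a holomorphic section of $S$. Proposition \ref{prop:duality} provides $s\in H^0(X,S)$ such that
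$$
\la\Omega,s\ra=s_0\,\Omega^\top
$$
is not identically zero. By Lemma \ref{lem:harmonic} and \eqref{eq:dH}, we have $ds+2i\partial\omega\wedge s=0$. The components of degrees one and three of this equation are
$$
ds_0=0,\qquad ds_2+2i\,s_0\,\partial\omega=0 .
$$
Therefore $s_0$ is a non-zero constant, and $\beta=-s_2/s_0$ solves \eqref{eq:split}. The last assertion is Lemma \ref{lem:HS}.
\end{proof}

If one of the spinors $\psi_j$ has a non-zero component of degree zero, it can play the role of $s$ in the proof. This is the case of symplectic type. The next example describes the simplest situation in which neither spinor can be used.

\begin{example}\label{ex:commuting}
Suppose that $TX=T_+\oplus T_-$ is the sum of two holomorphic foliations of positive rank, and that $\det T_\pm^*$ is trivialized by a closed holomorphic form $\Theta_\pm$. Let $\omega=\omega_++\omega_-$ be a pluriclosed metric for which the foliations are orthogonal and their leaves are K\"ahler. Setting $J=\pm I$ on $T_\pm$, we obtain a generalized K\"ahler structure with $H=-d^c\omega$ and
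$$
\psi_1=e^{i\omega}\wedge\Theta_+,\qquad\psi_2=e^{i\omega}\wedge\Theta_- .
$$
Every term of $\partial\omega$ contains a factor from $T_+^*$ and a factor from $T_-^*$, so both spinors are closed by \eqref{eq:dH}. Theorem \ref{th:split} shows that $\omega$ is Hermitian-symplectic.
\end{example}

\begin{example}\label{ex:Kodaira}
The second complex structure is essential. A primary Kodaira surface has a $(1,0)$-coframe with $d\varphi^1=0$ and $d\varphi^2=\varphi^1\wedge\bar\varphi^1$. The metric $\omega=i(\varphi^1\wedge\bar\varphi^1+\varphi^2\wedge\bar\varphi^2)$ is pluriclosed, and $\Omega=\varphi^1\wedge\varphi^2$ is holomorphic. However, $\dbar\bar\varphi^2=0$ and $\int\partial\omega\wedge\bar\varphi^2\neq0$, so $\partial\omega$ is not $\dbar$-exact. Every $s\in H^0(X,S)$ then has $s_0=0$, and $\Omega$ lies in the kernel of the pairing.

Some hypothesis on the canonical bundles is needed as well, since the Hopf surface $S^3\times S^1$ carries generalized K\"ahler structures with $[H_0]\neq0$ \cite{GKahler}.
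\end{example}

\section{Canonical metrics and variational approach}\label{sec:canonical}

\subsection{Variational interpretation}

In this section $m$ has holomorphically trivial canonical bundles. We write $\psi_j=e^{i\omega}\wedge s^{(j)}$ and fix the holomorphic volume form
$$
\Omega=\la s^{(2)},s^{(1)}\ra
$$
given by Proposition \ref{prop:trivial}. The \emph{dilaton functional} of \cite{GRST} is defined on hermitian metrics $\omega'$ on $Q$ by
$$
\cM(\omega')=\int_X\|\Omega\|_{\omega'}\frac{(\omega')^n}{n!}.
$$
By \cite[Sec. 4.2 and 4.3]{GRST}, its critical points in an Aeppli class are the K\"ahler metrics for which $\|\Omega\|_{\omega'}$ is constant. We put
$$
v_j=i^n\int_M(\psi_j,\bar\psi_j)>0 .
$$
By \eqref{eq:Stokes}, $v_j$ depends only on the twisted cohomology class of $\psi_j$.

\begin{proposition}\label{prop:dilaton}
With the norm of Lemma \ref{lem:W}, one has
\begin{equation}\label{eq:bound}
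\cM(\omega)=2^{-n/2}\int_M|\psi_1||\psi_2|\frac{\omega^n}{n!}\leqslant2^{-n/2}\sqrt{v_1v_2}.
\end{equation}
Furthermore, the following are equivalent:
\begin{enumerate}[i)]
\item $m$ is a generalized Calabi-Yau geometry;
\item equality holds in \eqref{eq:bound};
\item $\omega$ is a critical point of $\cM$ in its Aeppli class.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau$ be given by \eqref{eq:deftau}. At a point, write $\tau=h\,e_1\cdots e_n$ as in the proof of Lemma \ref{lem:W}. We have $\bar e_je_k+e_k\bar e_j=-\delta_{jk}$ and $\bar e_j\cdot\psi_1=0$. Thus, by \eqref{eq:Mukai},
$$
(\bar\psi_2,\psi_2)=|h|^2(\bar e_n\cdots\bar e_1e_1\cdots e_n\cdot\psi_1,\bar\psi_1)=(-1)^n|h|^2(\psi_1,\bar\psi_1),
$$
so that $|h|=|\psi_2|/|\psi_1|$. On the other hand, \eqref{eq:tau} gives $(\psi_2,\bar\psi_2)=\pm\Omega\wedge\nu$, and $\nu$ has norm $2^{n/2}|h|$ by \eqref{eq:nu}. Therefore
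$$
\|\Omega\|_\omega=2^{-n/2}|\psi_1||\psi_2| .
$$
Now \eqref{eq:bound} is the Cauchy-Schwarz inequality. Equality holds exactly when $e^\Phi=|\psi_2|^2/|\psi_1|^2$ is constant, so i) and ii) are equivalent.

If i) holds, then $\omega$ is K\"ahler and Ricci-flat by Theorem \ref{th:known} iii), which gives iii). If iii) holds, then $\rho_B(\omega)=0$. By Theorem \ref{th:known} i), $\Phi$ is pluriharmonic on the compact manifold $X'$, and hence constant.
\end{proof}

Conjecture \ref{conj} thus asks for a critical point of $\cM$ in the Aeppli class determined by $[m]$, together with a lift of this metric to $[m]$. The condition that $Q$ be split is necessary for the first step by \cite[Sec. 4.3]{GRST}, and Theorem \ref{th:split} verifies it.

\subsection{Existence of solutions}

Recall that a complex manifold is \emph{Hermitian-symplectic} if it carries a closed real two-form with positive definite $(1,1)$-part. We now state the two results quoted in the introduction. The first answers a question of Streets and Tian \cite{ST1}.

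\begin{theorem}[Chen-Zheng \cite{CZ}]\label{th:CZ}
A compact Hermitian-symplectic manifold admits a K\"ahler metric.
\end{theorem}

\begin{theorem}[Streets {\cite[Thm. 1.3]{Streets}}]\label{th:Streets}
Let $X$ be a compact K\"ahler manifold with $c_1(X)=0$ in $H^2(X,\RR)$. The pluriclosed flow starting at any pluriclosed metric exists for all time. It converges smoothly and exponentially to the unique Ricci-flat K\"ahler metric in the initial Aeppli class.
\end{theorem}

By interpolation, the convergence is exponential in every $C^k$ norm.

\begin{theorem}\label{th:main}
Let $m$ be a generalized K\"ahler structure on $M$ with holomorphically trivial canonical bundles. Then the class $[m]$ contains a unique generalized Calabi-Yau geometry $m_\infty=(g_\infty,b_\infty,I,J_\infty)$, and $g_\infty$ is K\"ahler and Ricci-flat for both $I$ and $J_\infty$. The generalized K\"ahler-Ricci flow starting at $m$ exists for all time, stays in $[m]$, and converges smoothly and exponentially to $m_\infty$.
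\end{theorem}

\begin{proof}
By Theorem \ref{th:split} and Theorem \ref{th:CZ}, $X$ is K\"ahler, and $K_X$ is trivial by Proposition \ref{prop:trivial}. Theorem \ref{th:Streets} then gives a solution $\omega_t$ of the pluriclosed flow on $[0,\infty)$, starting at $\omega$ and converging to a Ricci-flat K\"ahler metric $\omega_\infty$. Let $m_t\in[m]$ be the corresponding solution of the generalized K\"ahler-Ricci flow, as in Theorem \ref{th:known} ii).

We first take the limit of $m_t$. Since $\rho_B(\omega_\infty)=0$, the forms $\kappa_t=-\rho_B(\omega_t)$ decay exponentially in every $C^k$ norm. The same holds for all their time derivatives, by induction, because $\dot\kappa_t$ is obtained by applying the linearization of $-\rho_B$ at $\omega_t$ to $\kappa_t^{1,1}$. The map $\cA$ in \eqref{eq:canonical} is independent of $t$, so $(g_t,b_t,J_t)$ converges smoothly and exponentially to a limit $(g_\infty,b_\infty,J_\infty)$. The tensor $g_\infty$ is positive definite, and the other conditions defining a generalized K\"ahler structure pass to smooth limits. Hence $m_\infty=(g_\infty,b_\infty,I,J_\infty)$ is generalized K\"ahler.

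Next we show that $m_\infty$ is a generalized Calabi-Yau geometry. Let $\psi_j^t$ be closed spinors for $m_t$, normalized to have unit $L^2$ norm. By Lemma \ref{lem:harmonic}, they lie in the kernels of elliptic operators whose coefficients converge smoothly. Along a sequence $t_k\to\infty$ they therefore converge smoothly to non-zero closed sections $\psi_j^\infty$ of the canonical bundles of $m_\infty$. These correspond to non-zero holomorphic sections of the line bundles $S^0$ and $S^n$ of $m_\infty$. As $X$ is connected, their product under Proposition \ref{prop:trivial} is a non-zero holomorphic section of the trivial bundle $K_X$, and so it has no zeros. Thus $\psi_1^\infty$ and $\psi_2^\infty$ vanish nowhere. The metric $\omega_\infty$ is a critical point of the dilaton functional, and Proposition \ref{prop:dilaton} proves the claim.

It remains to see that $m_\infty\in[m]$. Fix $x_0\in M$. By Theorem \ref{th:known} i), we have $\kappa_t=d(J_tdf_t)$ for a unique function $f_t$ with $f_t(x_0)=0$. Let $\Lambda_t$ denote contraction with the hermitian form of $(g_t,J_t)$, and put $P_tf=\Lambda_t\,d(J_tdf)$. For $t\in[0,\infty]$ these operators form a compact family of elliptic operators, and the kernel of each consists of the constants, by the maximum principle. Hence, for a fixed H\"older exponent $a\in(0,1)$,
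$$
\|f\|_{C^{k+2,a}}\leqslant C_k\|P_tf\|_{C^{k,a}}\qquad\text{whenever } f(x_0)=0,
$$
with $C_k$ independent of $t$. Applying this estimate to the equation $P_tf_t=\Lambda_t\kappa_t$ and to its time derivatives, we find by induction that $f_t$ decays exponentially with all its derivatives in space and time.

Now set $t(u)=u/(1-u)$ for $u\in[0,1)$. The derivatives of $t(u)$ grow polynomially in $t$. Therefore the functions $t'(u)f_{t(u)}$ extend smoothly by zero to $u=1$, and the path $m_{t(u)}$ extends smoothly by $m_\infty$. This is an exact canonical deformation on $[0,1]$ which joins $m$ to $m_\infty$.

Finally, uniqueness and the K\"ahler property for $J_\infty$ follow from Theorem \ref{th:known} iii).
\end{proof}

\subsection{Structure of the solutions}

Combining Theorem \ref{th:main} with the Beauville-Bogomolov decomposition \cite{Beauville}, we can describe all the structures covered by Definition \ref{def:trivial}. For generalized Calabi-Yau geometries, the use of this decomposition is due to \cite{AFSU}.

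\begin{corollary}\label{cor:structure}
Let $m$ have holomorphically trivial canonical bundles. Then $X$ and $X'$ are K\"ahler manifolds with trivial canonical bundle, and $\sigma$ has constant rank. Furthermore, on a finite cover of $M$, the triple $(g_\infty,I,J_\infty)$ is a product of factors of the following kinds:
\begin{enumerate}[i)]
\item a flat torus with two constant orthogonal complex structures;
\item a simply connected manifold with holonomy $\mathrm{SU}(k)$, $k\geqslant3$, on which $J_\infty=\pm I$;
\item a simply connected manifold with holonomy $\mathrm{Sp}(k)$, on which $I$ and $J_\infty$ belong to the twistor sphere.
\end{enumerate}
\end{corollary}

\begin{proof}
The claim about $X$ was shown above, and the claim about $X'$ follows from it by Remark \ref{rem:symmetry}. The tensor $\sigma$ is the same for $m$ and $m_\infty$. It is parallel for $g_\infty$, and so it has constant rank.

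A finite cover of $(X,g_\infty)$ is a product of a flat torus and simply connected factors with holonomy $\mathrm{SU}(k)$, $k\geqslant 3$, or $\mathrm{Sp}(k)$. The tangent spaces of the factors are the isotypic components of the holonomy representation, so they are preserved by the parallel endomorphism $J_\infty$. To conclude, note that the commutant of $\mathrm{SU}(k)$ is $\CC$ for $k\geqslant3$, and that the commutant of $\mathrm{Sp}(k)$ is $\mathbb H$.
\end{proof}

Let $\mathcal{GK}^{I,\sigma}(m)$ be the space of structures joined to $m$ by canonical deformations, exact or not. It is conjectured in \cite[Conj. 1.4]{AFSU} that this space is always contractible.

\begin{corollary}\label{cor:contractible}
If $m$ has holomorphically trivial canonical bundles, then $\mathcal{GK}^{I,\sigma}(m)$ is contractible.
\end{corollary}

\begin{proof}
This is proved in \cite{AFSU} when $m$ is a generalized Calabi-Yau geometry (see \cite[Sec. 1.6]{AFSU}). By Theorem \ref{th:main}, $\mathcal{GK}^{I,\sigma}(m)=\mathcal{GK}^{I,\sigma}(m_\infty)$.
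\end{proof}

Hitchin's definition of a generalized Calabi-Yau manifold \cite{Hitchin} involves a single closed pure spinor. By Proposition \ref{prop:trivial}, one such spinor suffices for all our results when $K_X$ is holomorphically trivial. Without this assumption we have no trivialization of $\cL$, and our method leaves the following open.

\begin{question}
Let $m$ be a generalized K\"ahler structure on a compact manifold such that $K_1$ has a nowhere vanishing $d_H$-closed section. Is $Q$ split?
\end{question}

\end{document}
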